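\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{rem}[definition]{Remark}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lem}[definition]{Lemma}
\newtheorem{coro}[definition]{Corollary}
\newtheorem{teo}[definition]{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}

\title{\bf On the $C^r$-stability of augmentations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every finite $r$ we construct proper smooth maps $\R^n\to\R^p$ which are $C^r$-stable but not $C^\infty$-stable. They fill an open set of the space of maps. In particular, neither $C^1$-stability nor Lipschitz stability implies smooth stability, and infinitely many of Thom's notions of stability are distinct. The maps are augmentations of an unfolding of a form whose Jacobian algebra has no zero divisors of low degree.
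\end{abstract}

\section{Introduction}

The stability of a smooth map $f:N^n\to P^p$ can be measured with changes of coordinates of any degree of differentiability. The resulting scale of notions goes back to Thom's lectures of 1959 (\cite{levine}), and most of the theory concerns its two ends. In \cite{matherII} and \cite{matherV}, Mather characterised the proper $C^\infty$-stable maps by an infinitesimal condition. In \cite{matherVI} he found the pairs $(n,p)$, the nice dimensions, in which they are dense. Topologically stable maps are dense among proper maps in all dimensions, so topological stability is a strictly weaker notion (see \cite{book}, and \cite{ruas} for a survey).

A map $f$ is $C^r$-stable if every map close to $f$ is equivalent to $f$ under $C^r$-diffeomorphisms of the source and target. For proper maps and $r\geq p+1$ this is the same as $C^\infty$-stability (Remark \ref{large}). In \cite{dpw}, du Plessis and Wall proved that in the nice dimensions a proper $C^1$-stable map is already $C^\infty$-stable, and that $C^1$-stable maps are dense in no other dimensions. This leaves the question of whether $C^1$-stability, or at least $C^r$-stability for some $r$ independent of the dimensions, always implies $C^\infty$-stability. To our knowledge it has not been decided for any $r\geq1$.

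In this paper we answer it in the negative for every $r$. Our main result (Theorem \ref{main}) is that for each $r\geq 1$ there is an explicit integer $m$ with the following property: if $p\geq 7^m$ and $n\geq p+m$, there is a non-empty open set of proper maps $\R^n\to\R^p$, all of which are $C^r$-stable and none of which is $C^{6m}$-stable.

The examples come from the operation of augmentation, in which the parameter of a stable unfolding is replaced by a function of new variables (\cite{cmw}, \cite{houston}). In \cite[Section 3]{orw}, Oset Sinha, Ruas and Wik Atique produce non-simple germs of corank 1 by showing that the smooth class of an augmentation remembers the augmenting function. We apply the same operation to parameters of very high order. Smooth equivalence still detects the critical points of the augmenting function, whereas $C^r$-equivalence forgets the function altogether.

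Section 2 fixes the notation and recalls the results of Mather that we need. Section 3 contains the main new ingredient, a form of degree 8 whose Jacobian algebra has no zero divisors up to a prescribed degree. We find it by reduction modulo 3. In Section 4 we deduce that the versal unfolding of this form is $C^r$-trivial along its parameters of highest order. The last section deals with the augmentations and proves the main result.

Several tools are borrowed. Trivialising an unfolding with liftable vector fields divided by a weighted control function is the method of Looijenga \cite{looijenga}, Wirthm\"uller \cite{wirth} and Damon \cite{damon} for topological triviality. Estimates like those of Lemma \ref{smooth} appear in \cite{ruassaia}. Duality in the Jacobian algebra is used to study versality in \cite{wirth} and \cite{dpwversal}. Deducing stability from a retraction of a stable map is the method of \cite{book}.

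\section{Notation}

Manifolds and maps are real and smooth unless we say otherwise. The space $C^\infty(N,P)$ carries the Whitney $C^\infty$ topology, in which the proper maps form an open set. For $1\leq r\leq\infty$, two maps $f,f'$ are \textit{$C^r$-equivalent} if $f\circ\phi=\psi\circ f'$ for some $C^r$-diffeomorphisms $\phi$ of $N$ and $\psi$ of $P$. The map $f$ is \textit{$C^r$-stable} if its class contains a neighbourhood of $f$.

For a germ or multigerm $f$ we write $\theta(f)$ for the module of vector fields along $f$, and $tf:\theta_n\to\theta(f)$ and $wf:\theta_p\to\theta(f)$ for the usual maps. The maximal ideals of the source and target are $\mathcal M_n$ and $\mathcal M_p$. The multigerm is \textit{stable} if $tf(\theta_n)+wf(\theta_p)=\theta(f)$. It is enough to check this modulo $f^*\mathcal M_p\,\theta(f)$.

\begin{teo}[\cite{matherII}, \cite{matherV}; see also \cite{vosegaard}]\label{mather}
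Let $F$ be a proper map whose multigerm at every finite subset of a fibre is stable. Then for every $F'$ near $F$ there are diffeomorphisms $\Phi$ and $\Psi$ with $F\circ\Phi=\Psi\circ F'$. They can be chosen to depend continuously on $F'$ and to be the identity for $F'=F$.
\end{teo}

By \cite{matherV}, the jet extension $j^kf$ is transverse at a point to the contact orbit through that point if and only if the germ of $f$ satisfies
\begin{equation}\tag{$T_k$}
tf(\theta_n)+wf(\theta_p)+(f^*\mathcal M_p+\mathcal M_n^{k+1})\theta(f)=\theta(f).
\end{equation}
This condition depends only on the $\mathcal A$-class of the $(k+1)$-jet.

Our maps will be projections $(x,w)\mapsto w$ of smooth hypersurfaces $\Gamma(x,w)=0$. For such a map, $\theta(f)/tf(\theta_n)$ is the algebra of germs modulo $\langle\Gamma,\partial_x\Gamma\rangle$, and $wf(\partial/\partial w_j)$ corresponds to $\partial\Gamma/\partial w_j$. Put $\Gamma_w=\Gamma(\cdot,w)$. A multigerm over $w$ is then stable if and only if the functions $\partial\Gamma/\partial w_j(\cdot,w)$ span the direct sum of the Tjurina algebras of $\Gamma_w$ at its points. Similarly, $(T_k)$ holds at $(x,w)$ if and only if these functions span
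\begin{equation}\label{tjurina}
\mathcal O_x/\big(\langle\Gamma_w,\partial_x\Gamma_w\rangle+\mathcal M_x^{k+1}\big).
\end{equation}

\begin{lem}\label{necessary}
A $C^{k+1}$-stable map satisfies $(T_k)$ at every point.
\end{lem}
\begin{proof}
Let $O\subset J^k(N,P)$ be the contact orbit of $j^kf(a)$. By Thom's transversality theorem there is a map $f'$, as close to $f$ as we like, with $j^kf'$ transverse to $O$. We may assume that $f\circ\phi=\psi\circ f'$ with $\phi,\psi$ of class $C^{k+1}$. Replacing them by their Taylor polynomials, we see that the $(k+1)$-jets of $f$ at $a$ and of $f'$ at $a'=\phi^{-1}(a)$ are $\mathcal A$-equivalent. So $j^kf'(a')\in O$ and $f'$ satisfies $(T_k)$ at $a'$. Hence $f$ satisfies it at $a$.
\end{proof}

\begin{rem}\label{large}
The same argument with multijets, together with \cite[Theorem 4.1]{matherV}, gives the known fact that a proper $C^{p+1}$-stable map is $C^\infty$-stable. The dimensions of our examples must therefore grow with $r$.
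\end{rem}

\begin{definition}
Let $H(a,\lambda)=(h_\lambda(a),\lambda)$ be a stable unfolding of $h=h_0$, and let $\gamma$ be a map into the space of parameters. The augmentation of $h$ by $H$ and $\gamma$ is $A_{H,\gamma}(h)(a,z)=(h_{\gamma(z)}(a),z)$.
\end{definition}

Unlike in \cite{orw}, we allow several parameters and do not require $\gamma(0)=0$. From here on $r\geq1$ is a fixed integer and
$$K=8r+8,\qquad \ell=K+2,\qquad m=4K(4K-1)\ell .$$

\section{Jacobian algebras without zero divisors of low degree}

\begin{definition}
A graded algebra is a domain up to degree $K$ if the product of two non-zero homogeneous elements is non-zero whenever their degrees add up to at most $K$.
\end{definition}

We want a form whose Jacobian algebra has this property. The Fermat form does not have it. We first find an example over $\Bbbk=\overline{\mathbb F}_3$, where cubes behave as constants under differentiation.

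\subsection{A chain of binomials}

Consider the polynomial ring over $\Bbbk$ in the variables $x_1,\ldots,x_\ell$, $b_0,\ldots,b_\ell$, $c_0,\ldots,c_\ell$. Put $B_i=(b_ic_i)^3$, $x_0=x_1$ and $x_{\ell+1}=x_\ell$, and let
$$E_i=B_{i-1}x_{i-1}-B_ix_{i+1},\qquad i=1,\ldots,\ell .$$

\begin{lem}\label{chain}
i) $E_1,\ldots,E_\ell$ is a regular sequence.

ii) The ideal $\langle E_1,\ldots,E_\ell\rangle$ is contained in a homogeneous prime ideal with which it agrees in degrees at most $K$.
\end{lem}
\begin{proof}
i) Fix a point $x$ with exactly $\nu$ zero coordinates, and regard the equations $E_i=0$ as a linear system in $B_0,\ldots,B_\ell$. The equations with $x_{i-1}\neq0$ are independent, and so are those with $x_{i+1}\neq0$. The two lists $x_0,\ldots,x_{\ell-1}$ and $x_2,\ldots,x_{\ell+1}$ together contain each coordinate twice, so one of them has at most $\nu$ zeros. Thus the system has rank at least $\ell-\nu$. It follows that the zero set of the $E_i$ has codimension $\ell$ in the space of the $(x,B)$. All fibres of the map $(b,c)\mapsto B$ have the same dimension, so the codimension is also $\ell$ in the space of the $(x,b,c)$. This proves i).

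ii) We use the standard description of toric ideals (\cite[Chapter 4]{sturmfels}). Let $\varepsilon_i$ be the exponent vector of $B_{i-1}x_{i-1}/(B_ix_{i+1})$, and let $L$ be the group of integer vectors in the rational span of the $\varepsilon_i$. Let $\mathfrak p$ be the span of the differences of monomials $M-M'$ such that the exponent vector of $M/M'$ lies in $L$. It is a homogeneous ideal containing the $E_i$. It is prime, because it is the kernel of the natural map to the group ring of the free abelian group $\Z^{3\ell+2}/L$.

Take such a binomial of degree at most $K$, and let $\sum_{i=1}^\ell t_i\varepsilon_i$, with $t_i\in\mathbb Q$, be the exponent vector of $M/M'$. Extend the sequence $t_i$ to all $i\in\Z$ by the rules $t_{1-i}=-t_i$ and $t_{i+2\ell}=t_i$. Then in $M/M'$:
\begin{enumerate}
\item[a)] the exponent of $x_i$ is $t_{i+1}-t_{i-1}$, for $0\leq i\leq\ell+1$;
\item[b)] the exponent of $b_i$ and of $c_i$ is $3(t_{i+1}-t_i)$ for $0<i<\ell$, and half of this for $i=0,\ell$.
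\end{enumerate}
Since $\deg M+\deg M'\leq2K$, at most $K$ of the differences in b) are non-zero. As $\ell-1>K$, we have $t_j=t_{j+1}$ for some $j$ with $0<j<\ell$. By a) and $t_0=-t_1$ we have $t_i\equiv(-1)^{i-1}t_1$ modulo $\Z$, so $2t_1\in\Z$. The exponent of $b_0$ is $3t_1$, which is also an integer. Therefore all the $t_i$ are integers.

We show that $M-M'\in\langle E_1,\ldots,E_\ell\rangle$ by induction on $\sum_{i=1}^\ell|t_i|$. There is nothing to prove if this sum is zero. Otherwise the maximum $T$ of the extended sequence is positive. One of the pairs $(t_j,t_{j+1})$ and $(t_{-j},t_{1-j})$ consists of two terms smaller than $T$. Moving to the right from that pair until the value $T$ first occurs, we find an index $i$ with
$$t_i=T,\qquad t_{i-1}<T,\qquad t_{i-2}<T .$$
We may take $1-\ell\leq i\leq\ell$.

If $i\geq1$, then $B_{i-1}x_{i-1}$ divides $M$ by a) and b). Replacing this factor by $B_ix_{i+1}$ changes $M$ by a multiple of $E_i$ and lowers $t_i$ by one. If $i\leq0$, put $i'=1-i$. Then $t_{i'}=-T$ is smaller than $t_{i'+1}$ and $t_{i'+2}$, so $B_{i'}x_{i'+1}$ divides $M$. Replacing this factor by $B_{i'-1}x_{i'-1}$ changes $M$ by a multiple of $E_{i'}$ and raises $t_{i'}$ by one. In both cases the degree is unchanged and $\sum|t_i|$ decreases.
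\end{proof}

\subsection{A form of degree 8}

We now join many chains in such a way that a calculation in low degree involves only a few of them, in independent variables. The multigrading we use is similar to that of the ideals studied in \cite{concawelker}.

\begin{lem}\label{charthree}
There is a form $g_0$ of degree $8$ in $m$ variables over $\Bbbk$ whose Jacobian algebra is a domain up to degree $K$. In degrees at most $K$, this algebra has the Hilbert function of a complete intersection of $m$ forms of degree $7$.
\end{lem}
\begin{proof}
Let $S$ be the polynomial ring in the $m$ variables $x_{\alpha\beta i}$, where $\alpha\neq\beta$ belong to $\{1,\ldots,4K\}$ and $1\leq i\leq\ell$. Let $V_\alpha$ be the span of the variables with first index $\alpha$. It has dimension $(4K-1)\ell$. Grade $S$ by $\Z^{4K}$, giving $V_\alpha$ the $\alpha$-th basis vector as its degree.

For each pair $(\alpha,\beta)$ and each $0\leq i\leq\ell$, choose general linear forms $b_{\alpha\beta i},c_{\alpha\beta i}\in V_\beta$. Omitting the indices $\alpha\beta$ on the right, put
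$$g_{\alpha\beta}=\tfrac12B_0x_1^2+\sum_{i=1}^{\ell-1}(-1)^iB_ix_ix_{i+1}+\tfrac12(-1)^\ell B_\ell x_\ell^2,\qquad g_0=\sum_{\alpha\neq\beta} g_{\alpha\beta}.$$
All the derivatives of the cubes $B_i$ vanish. Hence
$$\partial g_0/\partial x_{\alpha\beta i}=(-1)^{i-1}E_{\alpha\beta i},$$
where $E_{\alpha\beta i}$ is the binomial $E_i$ evaluated at the forms with indices $\alpha\beta$. In particular the Jacobian ideal $J$ is multigraded.

Let $I$ be a set of at most $K$ indices. Let $S_I$ be the subring generated by the $V_\alpha$ with $\alpha\in I$, and let $J_I\subset S_I$ be the ideal generated by the $E_{\alpha\beta i}$ with $\alpha,\beta\in I$. In the multidegrees supported on $I$, the algebras $S/J$ and $S_I/J_I$ coincide.

The linear forms $x,b,c$ with both indices in $I$ which lie in a given $V_\beta$ number at most $(K-1)(3\ell+2)<\dim V_\beta$. By the general choice they are linearly independent, for every $I$. So $S_I/J_I$ is the tensor product of a polynomial ring and of copies of the algebra defined by one chain. A tensor product of finitely generated domains over $\Bbbk$ is a domain. By Lemma \ref{chain}, $S_I/J_I$ is therefore a complete intersection and a domain up to degree $K$.

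Every multidegree of total degree at most $K$ is supported on such a set $I$. This gives the Hilbert function. Finally, take two non-zero homogeneous elements of $S/J$ whose degrees add up to at most $K$. Their leading multihomogeneous components, for the lexicographic order, lie in a single $S_I/J_I$. Their product is non-zero, and it is the leading component of the product of the two elements.
\end{proof}

\begin{prop}\label{form}
There is a positive definite real form $g$ of degree $8$ in $m$ variables, with an isolated complex singularity, whose complex Jacobian algebra is a domain up to degree $K$.
\end{prop}
\begin{proof}
Let $X$ be the affine space over $\Z$ of forms of degree 8 in $m$ variables. The degree $e$ part of the Jacobian algebra of the universal form is the cokernel $\mathcal Q_e$ of a matrix over $X$. At the generic point of $X$ the partial derivatives form a regular sequence. By Lemma \ref{charthree}, for $e\leq K$ the matrix therefore has its generic rank at $g_0$. So these $\mathcal Q_e$ are locally free on an open neighbourhood $X'$ of $g_0$.

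For $e+e'\leq K$, the pairs of lines in $\mathcal Q_e$ and $\mathcal Q_{e'}$ with zero product form a closed subset of a product of projective bundles over $X'$. Its image in $X'$ is closed and does not contain $g_0$. Hence there is a non-zero polynomial with integer coefficients such that every complex form at which it does not vanish has the required Jacobian algebra. The forms with an isolated singularity are also a non-empty Zariski open set. The positive definite real forms are Zariski dense, so one of them lies in both sets.
\end{proof}

Fix such a form $g$, and let $Q=\bigoplus Q_e$ be its real Jacobian algebra. It is a complete intersection of dimension $\mu=7^m$, with socle in degree $\sigma=6m$. The pairings $Q_e\times Q_{\sigma-e}\to Q_\sigma$ are perfect. In particular $\dim Q_{\sigma-1}=m$ and $\dim Q_\sigma=1$. Put
$$D=\sigma-K+6,\qquad\text{so that}\qquad (\sigma-1)-D=8r+1 .$$

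\begin{coro}\label{gap}
If $\psi\in Q\otimes\C$ is non-zero and homogeneous of degree $d\leq7$, then the ideal generated by $\psi$ contains $Q_e\otimes\C$ for every $e>D$.
\end{coro}
\begin{proof}
For $D<e\leq\sigma$ we have $\sigma-e+d\leq K$, so multiplication by $\psi$ is injective in degree $\sigma-e$. Its transpose is multiplication by $\psi$ from degree $e-d$ to degree $e$, which is therefore surjective.
\end{proof}

\section{Triviality of the unfolding}

Choose monomials $e_0=1,e_1,\ldots,e_{\mu-1}$ which form a basis of $Q$, and let $d_j=\deg e_j$. Put
$$G(x,u)=g(x)+\sum_{j=0}^{\mu-1}u_je_j(x).$$
Give each $x_i$ the weight 1 and $u_j$ the weight $w_j=8-d_j$, so that $G$ has weight 8. A convergent power series is \textit{homogeneous} if all its monomials have the same weight. We write $u_+$ for the $u_j$ of positive weight. We call $l$ a \textit{top index} if $d_l\geq\sigma-1$. There are $m+1$ top indices, and we write $u=(v,\lambda)$, where $\lambda$ consists of the corresponding coordinates.

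\subsection{A division property}

For a common multiple $c$ of the positive weights, put
$$\rho(u)=\sum_{w_j>0}u_j^{2c/w_j}.$$
This polynomial has weight $2c$.

\begin{lem}\label{division}
If $c$ is large, then for each top index $l$ there are homogeneous convergent series $\alpha(x,u)$, $\chi_i(x,u)$ and $\zeta_j(u)$ such that
\begin{equation}\label{div}
\rho\,e_l=\alpha G+\sum_{i=1}^m\chi_i\frac{\partial G}{\partial x_i}+\sum_{d_j\leq D}\zeta_je_j .
\end{equation}
Their weights are $2c+d_l-8$, $2c+d_l-7$ and $2c+d_l-d_j$ respectively.
\end{lem}
\begin{proof}
First consider $G_+=g+\sum_{w_j>0}u_je_j$. The positively graded algebra $\R[x,u_+]/\langle G_+,\partial_xG_+\rangle$ is generated by the $e_j$ as a module over $\R[u_+]$. Let $\mathcal R_+$ be its quotient by the submodule generated by the $e_j$ with $d_j\leq D$.

Fix a complex value $u_+\neq0$. The ideal $\langle G_+,\partial_xG_+\rangle\subset\C[x]$ contains
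$$8G_+-\sum_i x_i\frac{\partial G_+}{\partial x_i}=\sum_{w_j>0}w_ju_je_j .$$
The form $\psi$ of highest degree in this polynomial has degree at most 7 and is non-zero in $Q\otimes\C$. The form of highest degree in $\partial G_+/\partial x_i$ is $\partial g/\partial x_i$. By Corollary \ref{gap} and induction on the degree, every polynomial is congruent modulo this ideal to a linear combination of the $e_j$ with $d_j\leq D$. So the complex support of $\mathcal R_+$ is at most the origin. Hence $\mathcal R_+$ has finite dimension, and it vanishes in all weights greater than or equal to some $k_0$.

Now let $\mathcal T=\R\{x,u\}/\langle G,\partial_xG\rangle$. By the preparation theorem it is generated by the $e_j$ over $\R\{u\}$. Let $\mathcal R$ be its quotient by the submodule generated by the $e_j$ with $d_j\leq D$. Let $\mathcal R'\subset\mathcal R$ be the submodule generated by the monomials in $(x,u_+)$ of weight at least $k_0$.

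If $M$ is such a monomial, of weight $k$, then
$$M=\alpha G_++\sum_i\chi_i\frac{\partial G_+}{\partial x_i}+\sum_{d_j\leq D}\zeta_j(u_+)e_j$$
with homogeneous polynomial coefficients. Since $G-G_+=\sum_{d_j\geq8}u_je_j$, in $\mathcal R$ we obtain
$$M=-\sum_{d_j\geq8}u_j\Big(\alpha e_j+\sum_i\chi_i\frac{\partial e_j}{\partial x_i}\Big).$$
The bracket is a polynomial in $(x,u_+)$ of weight $k-8+d_j\geq k_0$. Thus $\mathcal R'=\langle u\rangle\mathcal R'$, and $\mathcal R'=0$ by Nakayama's lemma.

If $2c\geq k_0$, it follows that $\rho e_l=0$ in $\mathcal R$. This gives (\ref{div}), and we may replace the coefficients by their homogeneous components of the stated weights.
\end{proof}

\subsection{Liftable vector fields of class $C^r$}

\begin{lem}\label{smooth}
Let $a=(a_i)$ be variables with weights $\omega_i\in\{1,\ldots,8\}$, let $b$ be variables of non-positive weight, and put $\|a\|=\sum|a_i|^{1/\omega_i}$. Let $\varphi(a,b)$ and $\pi(a,b)$ be homogeneous convergent series of weights $2c+e$ and $2c$, with $e>8r$. Suppose that $\pi\geq C\|a\|^{2c}$ near the origin for some $C>0$. Then $\varphi/\pi$, extended by zero on $a=0$, is of class $C^r$ near the origin.
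\end{lem}
\begin{proof}
A homogeneous series of weight $k>0$ lies in the ideal generated by the monomials in $a$ of weight at least $k$. It is therefore $O(\|a\|^k)$. A derivative of order $\nu$ of $\varphi/\pi$ is the quotient by $\pi^{\nu+1}$ of a homogeneous series of weight at least $2c(\nu+1)+e-8\nu$. So it is $O(\|a\|^{e-8\nu})$, and for $\nu\leq r$ it extends continuously by zero. A line parallel to a coordinate axis either lies in $a=0$ or meets it at most once. By the mean value theorem, these extensions are the derivatives of the extended function.
\end{proof}

Let $y\in\R^s$, with $s\geq0$, be further variables of weight 4. For small positive numbers $\epsilon,\delta_0,\delta$, chosen in this order, put
\begin{align*}
\mathbf P&=\{u:\ |u_0|<\delta_0,\ |u_j|<\delta\text{ for }j\geq1\}=V\times\Lambda,\\
\mathbf N&=\{(x,y,u):\ G(x,u)+|y|^2=0,\ |(x,y)|<\epsilon,\ u\in\mathbf P\}.
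\end{align*}
Here $v\in V$ and $\lambda\in\Lambda$. Let $H:\mathbf N\to\mathbf P$ be the projection. We use $(x,y,u_1,\ldots,u_{\mu-1})$ as coordinates on $\mathbf N$. In them $H$ is a polynomial unfolding, with parameters $\lambda$, of its restriction $h$ over $\lambda=0$.

\begin{prop}\label{fields}
The numbers $\epsilon,\delta_0,\delta$ can be chosen so that:
\begin{enumerate}
\item[i)] $H$ is proper, and $\mathbf N$ is diffeomorphic to $\R^{m+s}\times(-\delta,\delta)^{\mu-1}$ by a map preserving $u_1,\ldots,u_{\mu-1}$;
\item[ii)] all the multigerms of $H$ are stable;
\item[iii)] for each top index $l$ there are $C^r$ vector fields $\xi_l$ on $\mathbf N$ and $\eta_l$ on $\mathbf P$ such that $dH\circ\xi_l=\eta_l\circ H$. Moreover $\eta_l-\partial/\partial u_l$ has no component along $\lambda$ and vanishes on $u_+=0$.
\end{enumerate}
\end{prop}
\begin{proof}
i) The function $g+|y|^2$ is positive and has positive radial derivative away from the origin. Consider $g+|y|^2+\sum_{j\geq1}u_je_j$ on the closed ball of radius $\epsilon$. For $\delta_0$ small and then $\delta$ small, it is greater than $-\delta_0$ everywhere and greater than $\delta_0$ on the boundary. It has positive radial derivative wherever it is at least $\delta_0/2$. So $H$ is proper. Moreover the slices of $\mathbf N$ with $u_1,\ldots,u_{\mu-1}$ fixed are star-shaped discs, whose radius is a smooth function of the direction and of the parameters.

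ii) This is the openness of versality. The complex space $G=\partial_xG=0$ is finite over the space of the $u$ near the origin. The $e_j$ generate the direct image of its structure sheaf at $u=0$, hence also nearby. So for small $u$ they span the direct sum of the Tjurina algebras at the singular points of the fibre. The term $|y|^2$ does not change these algebras.

iii) With the coefficients of (\ref{div}), define
$$\eta_l=\frac{\partial}{\partial u_l}-\sum_{d_j\leq D}\frac{\zeta_j}{\rho}\frac{\partial}{\partial u_j},\qquad
\xi_l=\eta_l-\sum_i\frac{\chi_i}{\rho}\frac{\partial}{\partial x_i}+\frac{\alpha}{2\rho}\sum_iy_i\frac{\partial}{\partial y_i}.$$
Where $\rho\neq0$, equation (\ref{div}) gives
$$\xi_l(G+|y|^2)=\frac{\alpha}{\rho}\,(G+|y|^2).$$
So $\xi_l$ is tangent to $\mathbf N$ there and lifts $\eta_l$. The weight of $\zeta_j/\rho$ is $d_l-d_j\geq8r+1$. By Lemma \ref{smooth}, $\eta_l$ extends as a $C^r$ field with the stated properties.

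On $\mathbf N$ we substitute $u_0=-g-|y|^2-\sum_{j\geq1}u_je_j$, which preserves homogeneity. Let $a$ denote the coordinates of positive weight on $\mathbf N$, and $b$ the others. When $b=0$, the function $\rho\circ H$ is homogeneous in $a$. It is positive for $a\neq0$, because $g+|y|^2$ is positive away from the origin. The terms involving $b$ change $u_0$ by $O(|b|\,|x|^8)$. Hence $\rho\circ H\geq C\|a\|^{2c}$ near the origin.

The quotients $\chi_i/\rho$ and $\alpha y_i/\rho$ have weights $d_l-7$ and $d_l-4$, both greater than $8r$. By Lemma \ref{smooth}, $\xi_l$ extends as a $C^r$ field on $\mathbf N$. The relation $dH\circ\xi_l=\eta_l\circ H$ holds everywhere by continuity.
\end{proof}

For $t=(t_l)\in\R^{m+1}$, let $\Xi_t$ and $\Theta_t$ be the time one maps of the fields $\sum t_l\xi_l$ and $\sum t_l\eta_l$. They are local diffeomorphisms of class $C^r$, jointly in the point and in $t$. They are defined on open neighbourhoods of $t=0$, where they are the identity. They translate $\lambda$ by $t$. By the uniqueness of integral curves,
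\begin{equation}\label{flows}
H\circ\Xi_t=\Theta_t\circ H
\end{equation}
wherever $\Xi_t$ is defined.

\section{Stability of augmentations}

Let $Z$ be the open unit ball of $\R^q$, with $q\geq0$, and let $\gamma:Z\to\Lambda$ be smooth. The augmentation $A_{H,\gamma}(h)$ is the restriction of
$$F=H\times\mathrm{id}:\mathbf N\times Z\longrightarrow\mathbf P\times Z$$
to the submanifolds $N$ and $P$ defined by $\lambda=\gamma(z)$. By Proposition \ref{fields} it is proper, and $N\cong\R^n$ and $P\cong\R^p$, where
\begin{equation}\label{dims}
p=7^m-m-1+q,\qquad n=p+m-1+s .
\end{equation}

\subsection{Perturbations of an augmentation}

\begin{prop}\label{stable}
Let $f=A_{H,\gamma}(h)$. Every map $f'$ sufficiently close to $f$ has the following properties.
\begin{enumerate}
\item[i)] It is $C^r$-equivalent to $f$.
\item[ii)] It is smoothly equivalent to the restriction of $F$ over the graph $\lambda=\gamma'(v,z)$ of a smooth map $\gamma'$. As $f'$ tends to $f$, $\gamma'$ tends to $\gamma$ uniformly on compact sets.
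\end{enumerate}
\end{prop}
\begin{proof}
Let $i$ and $j$ be the inclusions of $N$ and $P$, which are closed submanifolds. Using $\tau=\lambda-\gamma(z)$ as a coordinate, we regard the source and target of $F$ as open subsets of $\R^n\times\R^{m+1}$ and $\R^p\times\R^{m+1}$. Then $F(a,\tau)=(f_\tau(a),\tau)$ with $f_0=f$.

Choose a smooth function $\beta$ on the source which equals 1 on $N$, and whose support lies in a closed tube around $N$ projecting properly onto $N$. Put
$$F'(a,\tau)=\big(f_\tau(a)+\beta(a,\tau)(f'(a)-f(a)),\ \tau\big).$$
For $f'$ near $f$ this map takes values in $\mathbf P\times Z$ and depends continuously on $f'$. It satisfies $F'\circ i=j\circ f'$ and $(F')^{-1}(P)=N$. Theorem \ref{mather} applies to $F$ by Proposition \ref{fields}. It gives diffeomorphisms $\Phi$ and $\Psi$, close to the identity, with $F\circ\Phi=\Psi\circ F'$.

It follows that $f'$ is smoothly equivalent to the restriction of $F$ over $\Psi(P)$. The projection of $\Psi\circ j$ to $V\times Z$ is close to the identity, so it is a diffeomorphism. Thus $\Psi(P)$ is a graph close to $P$, which proves ii).

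For i), define $C^r$ maps on neighbourhoods of $N$ and $P$ by
$$R_N(x,y,u,z)=(\Xi_{-\tau}(x,y,u),z),\qquad R_P(u,z)=(\Theta_{-\tau}(u),z).$$
They are retractions onto $N$ and $P$, and $f\circ R_N=R_P\circ F$ by (\ref{flows}). For $f'$ near $f$ the compositions
$$\phi=R_N\circ\Phi\circ i,\qquad \psi=R_P\circ\Psi\circ j$$
are defined, and
$$f\circ\phi=R_P\circ F\circ\Phi\circ i=R_P\circ\Psi\circ F'\circ i=\psi\circ f'.$$
The maps $\phi$ and $\psi$ are of class $C^r$ and are close to the identity in the Whitney $C^1$ topology. Diffeomorphisms are open in that topology (\cite[Chapter 2]{hirsch}), so $\phi$ and $\psi$ are $C^r$-diffeomorphisms.
\end{proof}

Thus every augmentation of $h$ by $H$ is $C^r$-stable. We now choose one for which smooth instability cannot be removed by a perturbation. Let $\lambda_1$ and $\lambda_2$ be the coefficients of two basis monomials of degree $\sigma-1$. Fix $0<\kappa<\delta$, and let $\gamma$ be given by
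\begin{equation}\label{morse}
\lambda_1=\kappa,\qquad\lambda_2=\kappa|z|^2,
\end{equation}
with all other components zero.

\begin{prop}\label{unstable}
For this $\gamma$, every map sufficiently close to $A_{H,\gamma}(h)$ fails to satisfy $(T_{\sigma-1})$ at some point.
\end{prop}
\begin{proof}
By Proposition \ref{stable} ii), we may assume that the map is the projection to $(v,z)$ of the hypersurface
$$\Gamma=G(x,v,\gamma'(v,z))+|y|^2=0 .$$
Let $a(z)\in Q_{\sigma-1}$ be the sum of the terms $\gamma'_l(0,z)e_l$ with $d_l=\sigma-1$. Let $a_1(z)$ and $a_2(z)$ be its coefficients corresponding to $\lambda_1$ and $\lambda_2$.

On the ball $|z|\leq1/2$ the function $a_2/a_1$ is close to $|z|^2$, so it has an interior minimum $z_0$. (If $q=0$, $z_0$ is the only point of $Z$.) The non-zero linear form $a_1(z_0)\lambda_2-a_2(z_0)\lambda_1$ vanishes on $a(z_0)$ and on all the vectors $\partial a/\partial z_i(z_0)$. These vectors therefore span a proper subspace $W$ of $Q_{\sigma-1}$.

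Consider the point $(x,y,v,z)=(0,0,0,z_0)$. The variables $y$ vanish in the algebra (\ref{tjurina}), so we may omit them. The equation of the fibre is then $\Gamma_0=g+\sum_l\gamma'_l(0,z_0)e_l$. The initial forms of its partial derivatives are the regular sequence $\partial g/\partial x_i$. Hence the graded algebra associated to $\mathcal O_x/\langle\partial_x\Gamma_0\rangle$ is $Q$. The $e_j$ with $d_j\leq\sigma-1$ therefore form a basis of
$$\mathcal B=\mathcal O_x/(\langle\partial_x\Gamma_0\rangle+\mathcal M_x^\sigma).$$

Euler's relation gives $8\Gamma_0=(9-\sigma)\,a(z_0)$ in $\mathcal B$. So the ideal generated by $\Gamma_0$ in $\mathcal B$ is the line spanned by $a(z_0)$. Also $\partial\Gamma/\partial z_i=\partial a/\partial z_i(z_0)$ in $\mathcal B$. The remaining derivatives $\partial\Gamma/\partial v_j$ number $\dim\mathcal B-\dim Q_{\sigma-1}$. Together with $W$ they cannot span $\mathcal B$. By the criterion (\ref{tjurina}), $(T_{\sigma-1})$ fails at this point.
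\end{proof}

\subsection{The main result}

\begin{teo}\label{main}
Let $r\geq1$, $K=8r+8$ and $m=4K(4K-1)(K+2)$. Suppose that $p\geq7^m-m-1$ and $n\geq p+m-1$. Then there is a non-empty open set $\mathcal U\subset C^\infty(\R^n,\R^p)$ of proper maps such that:
\begin{enumerate}
\item[i)] all the maps in $\mathcal U$ are $C^r$-equivalent, so each of them is $C^r$-stable;
\item[ii)] no map in $\mathcal U$ is $C^{6m}$-stable, and in particular none is $C^\infty$-stable.
\end{enumerate}
\end{teo}
\begin{proof}
Choose $q$ and $s$ to satisfy (\ref{dims}), and take $\gamma$ as in (\ref{morse}). Let $\mathcal U$ be a small open neighbourhood of the proper map $A_{H,\gamma}(h)$. Part i) follows from Proposition \ref{stable}. Part ii) follows from Proposition \ref{unstable} and Lemma \ref{necessary}, since $\sigma=6m$.
\end{proof}

\begin{coro}
There are infinitely many $k$ for which some proper map is $C^k$-stable but not $C^{k+1}$-stable.
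\end{coro}
\begin{proof}
For a map in $\mathcal U$, the largest $k$ for which it is $C^k$-stable satisfies $r\leq k<6m$, and $r$ is arbitrary.
\end{proof}

A $C^1$-diffeomorphism is locally bi-Lipschitz. So the maps in $\mathcal U$ are also stable under locally bi-Lipschitz changes of coordinates, and this kind of stability does not imply smooth stability either. The construction has the following local counterpart, where we take germs at the origin.

\begin{coro}\label{germs}
\begin{enumerate}
\item[i)] The germ $h$ is not stable, but every unfolding of $h$ is $C^r$-trivial. In particular $h$ is Lipschitz stable in the sense of \cite{cnr}.
\item[ii)] All the augmentations $A_{H,\gamma}(h)$, with $\gamma:(\R^q,0)\to(\R^{m+1},0)$, are $C^r$-equivalent to $h\times\mathrm{id}$.
\item[iii)] There are stable germs which are $C^r$-equivalent and whose local algebras are not isomorphic.
\end{enumerate}
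\end{coro}
\begin{proof}
i) The Tjurina algebra $Q$ has dimension $\mu$, while the target of $h$ has dimension $\mu-m-1$. So $h$ is not stable. Given a deformation $h^\nu$ of $h$, consider the deformation $H+(h^\nu-h,0)$ of $H$. It is trivial, because $H$ is a stable germ. Composing the trivialisation with the inclusions and retractions, as in the proof of Proposition \ref{stable}, gives a $C^r$ trivialisation of $h^\nu$.

ii) By (\ref{flows}), the maps $\Xi_{-\gamma(z)}$ and $\Theta_{-\gamma(z)}$ give the equivalence.

iii) For small $\lambda\neq0$, the maps $\Xi_\lambda$ and $\Theta_\lambda$ give a $C^r$-equivalence between the germ of $H$ at the origin and its germ at the point $x=y=v=0$ with parameter $\lambda$. Both germs are stable. Their local algebras are defined by $g+|y|^2$ and $g+|y|^2+\sum\lambda_le_l$. Both functions have a Jacobian algebra with basis $e_0,\ldots,e_{\mu-1}$. The first function is zero in its Jacobian algebra. By Euler's relation the second equals $\frac18\sum(8-d_l)\lambda_le_l\neq0$ in its own. So the Tjurina numbers are different.
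\end{proof}

Part ii) contrasts with \cite[Proposition 3.4]{orw}, where the smooth class of a corank 1 augmentation determines the contact class of the augmenting function. Part iii) contrasts with Mather's classification of stable germs by their local algebras (\cite{matherIV}).

\begin{rem}
Our maps are proper, but their source is not compact and $n-p$ is large. We do not know whether there are examples with compact source or with $n\leq p$. Nor do we know whether $C^k$-stability and $C^{k+1}$-stability differ for every $k$. We have made no attempt to minimise the dimensions.
\end{rem}

\end{document}
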